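\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks

\begin{document}
\title[Partial regularity of 3D power-law fluids]{Partial regularity of solutions to the 3D unsteady equations of power-law fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The viscosity of blood, polymer solutions and many other fluids depends on the shear rate. For such fluids even the unsteady Stokes problem is a quasilinear system, so the Caffarelli--Kohn--Nirenberg theory does not apply. We prove interior partial regularity for three dimensional unsteady flows with a nondegenerate stress of $p$-growth, $\frac95<p\le3$, in the shear thinning as well as the shear thickening case. For every bounded domain and every initial velocity of finite energy there is a global weak solution whose gradient is continuous outside a closed set of parabolic Hausdorff dimension at most three. At every time this set has zero volume. The main ingredient is a local energy inequality for the spatial increments of the velocity, which is iterated on cylinders with small Reynolds number.
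\end{abstract}
\maketitle

{\small {\bf Keywords:} power-law fluids, partial regularity, suitable weak solutions, local energy inequality}

{\small {\bf 2020 Mathematics Subject Classification:} 35Q35; 35B65; 76A05.}

\section{The question}

The motion of an incompressible fluid with shear dependent viscosity in $\Omega\times(0,\infty)$, $\Omega\subset\R^3$, is governed by the system
\begin{equation}\label{eq:pNS}
\left\{\begin{aligned}
&\partial_tu+\dv(u\otimes u)-\dv S(Du)+\nabla P=0,\\
&\dv u=0,
\end{aligned}\right.
\end{equation}
whose analysis was initiated by Ladyzhenskaya \cite{La} and Lions \cite{Lions}. Here $u$ is the velocity, $Du$ its symmetric gradient and $P$ the pressure. The stress $S$ is a $C^1$ map of the symmetric matrices into themselves with $S(0)=0$ and
\begin{equation}\label{eq:S}
S'(A)B:B\ge\nu(\mu+|A|)^{p-2}|B|^2,\qquad |S'(A)|\le\nu^{-1}(\mu+|A|)^{p-2},
\end{equation}
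where $\nu>0$ and, unless stated otherwise, $\mu=1$. Examples are the Carreau law $S(A)=(1+|A|^2)^{\frac{p-2}2}A$ and, for $p>2$, Ladyzhenskaya's law $S(A)=(\nu_0+\nu_1|A|^{p-2})A$. For $p=3$ the latter is the Smagorinsky model.

The existence theory is well developed. Weak solutions were constructed for $p\ge\frac{11}5$ in \cite{La,Lions}. In the periodic case, the monograph of M\'alek--Ne\v cas--Rokyta--R\r u\v zi\v cka \cite{MNRR} treats weak solutions for $p>\frac95$ and strong solutions for $p\ge\frac{11}5$. In general domains, Wolf \cite{Wolf} reached $p>\frac85$ by a local decomposition of the pressure, and Diening--R\r u\v zi\v cka--Wolf \cite{DRW} reached $p>\frac65$. For non-uniqueness results we refer to Burczak--Modena--Sz\'ekelyhidi \cite{BMS}.

Much less is known about the continuity of $\nabla u$. In two dimensions it was proved for periodic flows by Kaplick\'y--M\'alek--Star\'a \cite{KMS}. In three dimensions, partial regularity is available for steady flows (see Acerbi--Mingione \cite{AM}) and for parabolic systems without pressure (see Duzaar--Mingione--Steffen \cite{DMS}). For unsteady flows, the Newtonian case is the theorem of Scheffer \cite{Sch} and Caffarelli--Kohn--Nirenberg \cite{CKN}, with a simpler proof by Lin \cite{Lin}. Seregin \cite{Se} obtained partial regularity for nonlinear stresses with a potential of quadratic growth, that is, for $p=2$; this is the result closest to ours. For $p\ne2$, Guo--Zhu \cite{GZ} studied the boundedness of the velocity of shear thickening flows, Bae--Wolf \cite{BW} gave conditional regularity criteria, and Breit \cite{Br} proved an approximation lemma intended for a partial regularity theory. This leaves two questions.

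{\it Q1: For $p\neq2$, and in particular for shear thinning fluids ($p<2$), is $\nabla u$ continuous on an open set of full measure?}

{\it Q2: How large can the singular set be, and can it have positive volume at some instant?}

We answer Q1 and bound the singular set when
\begin{equation}\label{eq:p}
\tfrac95<p\le3,
\end{equation}
which is assumed from now on. The energy controls $u$ in $L^{5p/3}$, so the lower bound says exactly that the cubic energy flux is better than integrable.

For later rescaling we put a Reynolds number $\e\in(0,1]$ in front of the convective term and allow $\mu\in(0,1]$. The system \eqref{eq:pNS} is the case $\e=\mu=1$.

\begin{definition}\label{def}
A divergence free field $u$, locally in $L^\infty_tL^2_x\cap L^p_tW^{1,p}_x$, is a suitable weak solution in a space-time cylinder if $u=w+a$ and there is $\pi\in L^{3/2}_{loc}$ such that:

(i) $a$, $\nabla a$, $\nabla^2a$ are continuous, $\dv a=0$, and $\operatorname{curl}a$ does not depend on $t$;

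(ii) with $T=S(Du)-\pi I$, in the sense of distributions,
\begin{gather}
\partial_tw+\e\dv(u\otimes u)=\dv T,\label{eq:w}\\
\partial_t\frac{|w|^2}2+\dv\Big(\e u\frac{|w|^2}2-Tw\Big)+S(Du):Dw\le-\e(u\cdot\nabla a)\cdot w.\label{eq:LEI}
\end{gather}
\end{definition}

The field $\partial_ta$ is locally a gradient. It carries the harmonic part of the pressure, which need not be a function; this device is due to Wolf \cite{Wolf}. When $a=0$, \eqref{eq:LEI} is the usual local energy inequality. By \eqref{eq:w}, $u$ is continuous in time with values in distributions, so $u(\cdot,t)$ is defined for every $t$.

We call $z_0=(x_0,t_0)$ a regular point if $\nabla u$ is continuous near $z_0$. The remaining points form the relatively closed singular set $\Sigma$. We write
\[
Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0+r^2),\quad V(A)=(\mu+|A|)^{\frac{p-2}2}A,\quad \V=V(Du),
\]
and omit the centre when it is the origin.

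Our first result says that a flow with small Reynolds number is locally a strong solution.

\begin{theorem}\label{thm:strong}
There is $\e_0=\e_0(p,\nu)>0$ with the following property. Let $u$ be a suitable weak solution in $Q_4$ with $\e\le\e_0$ and $\mu\in(0,1]$. If
\begin{equation}\label{eq:small}
\sup_{Q_4}\big(|a|+|\nabla a|+|\nabla^2a|\big)\le1,\qquad\int_{Q_4}|w|^3+|\pi|^{\frac32}\le1,
\end{equation}
then in $Q_{1/2}$
\begin{equation}\label{eq:strong}
\nabla u\in L^\infty_tL^2_x,\qquad\nabla\V\in L^2_tL^2_x.
\end{equation}
\end{theorem}

For a linear stress, \eqref{eq:strong} already implies regularity. For a nonlinear stress we need a second criterion.

\begin{theorem}\label{thm:grad}
Let $u$ be a suitable weak solution of \eqref{eq:pNS} satisfying \eqref{eq:strong} near $z_0$, and put $X(r)=r^{-3}\int_{Q_r(z_0)}|\nabla\V|^2$. Each of the following conditions implies that $z_0$ is regular:

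(i) $\lim\limits_{r\to0}X(r)=0$ and $\limsup\limits_{r\to0}\fint_{B_r(x_0)}|\nabla u(x,t_0)|\,dx<\infty$;

(ii) $X(r)\le r^{\delta}$ for some $\delta>0$ and all small $r$.
\end{theorem}

The parabolic Hausdorff measure of a set $E\subset\R^4$ is
\[
\mathcal P^s(E)=\lim_{\delta\to0}\ \inf\Big\{\sum_jr_j^s:\ E\subset\bigcup_jQ_{r_j}(z_j),\ r_j\le\delta\Big\}.
\]
With respect to it, space-time has dimension five. The two criteria give the main conclusion.

\begin{corollary}\label{cor}
For every suitable weak solution of \eqref{eq:pNS}, $\mathcal P^s(\Sigma)=0$ for all $s>3$. Moreover, for every $t$ the set $\{x:(x,t)\in\Sigma\}$ has Lebesgue measure zero.
\end{corollary}

Finally, suitable weak solutions exist. Let $H$ and $W_p$ be the closures of the divergence free fields in $C_c^\infty(\Omega)$ with respect to the $L^2$ and $W^{1,p}$ norms.

\begin{theorem}\label{thm:exist}
Let $\Omega\subset\R^3$ be any bounded domain and $u_0\in H$. Then \eqref{eq:pNS} has a weak solution $u\in L^\infty(0,\infty;H)\cap L^p_{loc}([0,\infty);W_p)$ with $u(0)=u_0$ that is suitable in $\Omega\times(0,\infty)$. If $p\ge\frac{11}5$, every weak solution in this class is suitable.
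\end{theorem}

\begin{remark}
(i) No smallness or smoothness of the data is assumed, and $S$ need not have a potential. We know of no earlier unconditional partial regularity theorem for the gradient of unsteady shear thinning flows in three dimensions.

(ii) The bound three is the one that square integrable second derivatives give for parabolic systems in three space variables, without pressure or convection. The better bound of \cite{CKN} relies on the smoothness of solutions to the linear Stokes system. We do not claim that three is optimal.

(iii) We do not treat $p\le\frac95$, $p>3$, the degenerate law $\mu=0$, or boundary points.
\end{remark}

Section 2 contains the energy inequality for increments and other tools. Theorems \ref{thm:strong} and \ref{thm:grad} are proved in Sections 3 and 4, Corollary \ref{cor} in Section 5, and Theorem \ref{thm:exist} in Section 6.

The letter $C$ stands for constants depending on $p$ and $\nu$; further dependence is indicated where it occurs. We write $p'=\frac p{p-1}\ge\frac32$ and $\bar p=\min\{p,2\}$.

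\section{Preliminaries and technical lemmas}

We fix the exponents
\[
\kappa=\max\Big\{\frac53,\frac5{5-p}\Big\},\quad\gamma=2-\kappa(3-p),\quad\alpha=5-\frac6{\bar p},\quad d=3-\kappa(2-\bar p).
\]
Then $\alpha\le\bar p$, $d=8-\kappa(5-p)$, and
\begin{equation}\label{eq:exponents}
\gamma>0,\qquad5-2\kappa<\alpha\min\{1,p'/2\}.
\end{equation}
For $p\le2$ each inequality in \eqref{eq:exponents} is equivalent to $p>\frac95$. For $p\ge2$ they reduce to $3p>5$ and $4p^2-15p+15>0$.

For $0<r\le1$ put $\lambda=r^{-\kappa}$, $\tau=r^2\lambda^{2-p}$ and
\begin{equation}\label{eq:scaling}
(\tilde u,\tilde w,\tilde a)(x,t)=\frac1{\lambda r}(u,w,a)(rx,\tau t),\qquad\tilde\pi(x,t)=\lambda^{1-p}\pi(rx,\tau t).
\end{equation}
This is a suitable weak solution with Reynolds number $\e r^\gamma$ and stress $\lambda^{1-p}S(\lambda\,\cdot)$. The new stress satisfies \eqref{eq:S} with the same $\nu$ and with $\mu/\lambda$ in place of $\mu$. Integrals over corresponding sets are multiplied by the following factors:
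\begin{equation}\label{eq:factors}
\begin{gathered}
\iint|w|^3:\ r^{-d},\qquad\iint|\pi|^{\frac32}:\ r^{-d+\frac32\gamma},\\
\sup_t\int|w|^2,\quad\iint|\V|^2,\quad\iint|\pi|^{p'}:\ r^{2\kappa-5}.
\end{gathered}
\end{equation}

We use Korn's inequality and the interpolation inequality
\begin{equation}\label{eq:GN}
\|f\|_{L^{5q/3}(Q_R)}\le C\|f\|_{L^\infty_tL^2_x(Q_R)}^{2/5}\|f\|_{L^q_tW^{1,q}_x(Q_R)}^{3/5}\qquad\big(\tfrac95<q\le3,\ \tfrac12\le R\le2\big).
\end{equation}
We also use the iteration lemma \cite[Lemma 6.1]{Gi}: if $Z\geq0$ is bounded and $Z(\rho)\le\frac12Z(R)+K(R-\rho)^{-N}$ for $\rho_0\le\rho<R\le R_0$, then $Z(\rho_0)\le C(N)K(R_0-\rho_0)^{-N}$.

The following consequences of \eqref{eq:S} are standard (see \cite{DE}), with constants independent of $\mu$:
\begin{equation}\label{eq:mono}
\begin{gathered}
(S(A)-S(B)):(A-B)\simeq|V(A)-V(B)|^2\simeq(\mu+|B|+|A-B|)^{p-2}|A-B|^2,\\
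|S(A)-S(B)|\le C(\mu+|B|+|A-B|)^{p-2}|A-B|.
\end{gathered}
\end{equation}
In particular, for matrix fields $A,B$ on any measure space and $Y=\|V(A)-V(B)\|_2$,
\begin{equation}\label{eq:stress}
\begin{aligned}
&p\le2:&&\|S(A)-S(B)\|_{p'}\le CY^{2/p'},\quad\|S(A)-S(B)\|_2\le C\mu^{\frac{p-2}2}Y,\\
&p\ge2:&&\|S(A)-S(B)\|_{p'}\le C\big\|\mu+|A|+|B|\big\|_p^{\frac{p-2}2}Y.
\end{aligned}
\end{equation}
The function $(m+t)^{p-2}t^2$ is comparable to the convex function $\int_0^t(m+s)^{p-2}s\,ds$. Hence, for a probability measure $\sigma$ and a constant matrix $B$, Jensen's inequality gives
\begin{equation}\label{eq:Jensen}
\Big|V\Big(\int A\,d\sigma\Big)-V(B)\Big|^2\le C\int|V(A)-V(B)|^2d\sigma.
\end{equation}
Since $V$ is a bijection, $V(B)$ may be chosen to be any average of $V(A)$.

The splitting $u=w+a$ is not unique, and we shall use this freedom.

\begin{lemma}[Change of splitting]\label{lem:gauge}
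Let $g=c(t)+Ax$, where $c\in W^{1,3/2}$ and $A$ is a constant trace free matrix, and let $c_0\in L^{3/2}$. Then Definition \ref{def} also holds with
\[
w-g,\qquad a+g,\qquad\pi+c'(t)\cdot x+c_0(t).
\]
\end{lemma}

\begin{proof}
Condition (i) and \eqref{eq:w} are clear. Move all terms of \eqref{eq:LEI} to the left, and subtract the new expression from the old one. The time derivatives give $g\cdot\partial_tw+c'\cdot(w-g)$. The pressure terms give $g\cdot\nabla\pi-c'\cdot(w-g)$, the stress terms give $-g\cdot\dv S$, and the convective terms give $\e g\cdot(u\cdot\nabla u)$. The sum vanishes by \eqref{eq:w}.
\end{proof}

Let $\eta(y)=c\exp(-1/(1-|y|^2))$ be the standard mollifier on $B_1$, and let $f_\ell=f*\eta_\ell$, the convolution being in space. Define
\[
\delta f(x,y,t)=f(x-y,t)-f_\ell(x,t),\qquad[f]_s=\Big(\int|\delta f|^s\eta_\ell(y)\,dy\Big)^{1/s},
\]
\[
\|\delta f\|_{s,\rho}=\|[f]_s\|_{L^s(Q_\rho)},\qquad\langle f,g\rangle=(fg)_\ell-f_\ell g_\ell=\int\delta f\,\delta g\,\eta_\ell\,dy.
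\]
Note that $[f]_s^s\simeq\iint|f(x-y)-f(x-y')|^s\eta_\ell(y)\eta_\ell(y')\,dy\,dy'$. Since $\int|\nabla\eta|^2/\eta<\infty$ and $\eta\ge c$ on $B_{1/2}$,
\begin{equation}\label{eq:osc}
|\nabla f_\ell|\le C\ell^{-1}[f]_2,\qquad\int_{B_{\ell/4}}\Big|f-\fint_{B_{\ell/4}}f\Big|^s\le C\int_{B_{\ell/4}}[f]_s^s.
\end{equation}

The next inequality is the subgrid energy balance of turbulence theory \cite{Ge,CET}, written for suitable solutions. It replaces the method of difference quotients, which is not available here because translates of $u$ need not be admissible test functions when $p<\frac{11}5$.

\begin{lemma}[Local energy inequality for increments]\label{lem:subgrid}
Let $F=-u\cdot\nabla a$ and $J=\frac12\int u(x-y)|\delta w|^2\eta_\ell\,dy$. Then, with $S=S(Du)$,
\begin{multline}\label{eq:subgrid}
\tfrac12\partial_t[w]_2^2+\dv\big(\e J-\langle T,w\rangle\big)+c[\V]_2^2\\
\le\langle S,Da\rangle-\e\langle w_i,u_j\rangle\partial_j(w_i)_\ell+\e\langle F,w\rangle.
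\end{multline}
\end{lemma}

\begin{proof}
Write \eqref{eq:w} as $\partial_tw_i+\e\partial_j(u_jw_i)=\partial_jT_{ij}+\e F_i$, mollify, and multiply by $(w_i)_\ell$. This gives
\begin{multline*}
\partial_t\frac{|w_\ell|^2}2+\dv\Big(\e(uw_i)_\ell(w_i)_\ell-\e u_\ell\frac{|w_\ell|^2}2-T_\ell w_\ell\Big)+S_\ell:Dw_\ell\\
=\e\langle w_i,u_j\rangle\partial_j(w_i)_\ell+\e F_\ell\cdot w_\ell.
\end{multline*}
Subtract this from the mollification of \eqref{eq:LEI}. The resulting dissipation term is $\langle S,Du\rangle-\langle S,Da\rangle$. Writing $\langle S,Du\rangle$ as a double integral of differences and using \eqref{eq:mono}, we get $\langle S,Du\rangle\ge c[\V]_2^2$.
\end{proof}

\begin{lemma}\label{lem:incr}
Let $u$ be a suitable weak solution in $Q_2$ with
\begin{equation}\label{eq:norm}
\sup_{Q_2}\big(|a|+|\nabla a|+|\nabla^2a|\big)\le1,\qquad\int_{Q_2}|w|^3+|\pi|^{\frac32}\le1.
\end{equation}
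Then
\begin{equation}\label{eq:energy}
\|w\|_{L^\infty_tL^2_x(Q_{3/2})}+\|\nabla w\|_{L^p(Q_{3/2})}\le C.
\end{equation}
For $\ell\le\frac18$ put $Z_\ell(\rho)=\|[w]_2\|^2_{L^\infty_tL^2_x(Q_\rho)}+\|\delta\V\|_{2,\rho}^2$. Then for $\frac12\le\rho<R\le1$,
\begin{align}
Z_\ell(\rho)&\le C(\rho)\big(\ell^\alpha+\e\ell^{-1}\big),\label{eq:incr1}\\
Z_\ell(\rho)&\le C(\rho,R,\mu)\big(\ell^2+\ell^{-1}\|\delta w\|_{3,R}^3\big).\label{eq:incr2}
\end{align}
\end{lemma}

\begin{proof}
Test \eqref{eq:LEI} with $\zeta^3$ for a cut-off function $\zeta$. We have $S:Dw\ge c|Du|^p-C$ and $|S|^{3/2}\le C(1+|Du|^p)$. Young's and Korn's inequalities give \eqref{eq:energy}.

Next we split the pressure as in \cite{CKN}. By \eqref{eq:w}, $\Delta\,\delta\pi=\dv\dv(\delta S-\e\,\delta(u\otimes u))$. Let $\rho'=\frac12(\rho+R)$, and let $\chi\in C_c^\infty(B_R)$ be a standard cut-off equal to one on $B_{(\rho'+R)/2}$. In $Q_{\rho'}$,
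\begin{equation}\label{eq:split}
\delta\pi=\Pi_1+\e\Pi_2+\Pi_3,
\end{equation}
where
\[
\Pi_1=\Delta^{-1}\dv\dv(\chi\,\delta S),\qquad\Pi_2=-\Delta^{-1}\dv\dv(\chi\,\delta(u\otimes u)).
\]
The remainder $\Pi_3$ consists of integrals of $\delta\pi$, $\delta S$ and $\e\,\delta(u\otimes u)$ against smooth kernels supported in $\operatorname{supp}\nabla\chi$. Moving the increment onto these kernels gains a factor $\ell$. Together with the Calder\'on--Zygmund estimate, this gives, for $1<s<\infty$ and an absolute $N$,
\begin{equation}\label{eq:Pi}
\begin{gathered}
\|\Pi_1\|_{s,\rho'}\le C\|\delta S\|_{s,R},\qquad\|\Pi_2\|_{\frac32,\rho'}\le C\|\delta u\|_{3,R},\\
\|\Pi_3\|_{L^{3/2}_tL^\infty_{x,y}}\le C(R-\rho)^{-N}\ell.
\end{gathered}
\end{equation}

Test \eqref{eq:subgrid} with a cut-off between $Q_\rho$ and $Q_{\rho'}$. We have $|\delta a|+|\delta\nabla a|\le C\ell$. H\"older's inequality, \eqref{eq:osc} and \eqref{eq:Pi} give
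\[
Z_\ell(\rho)\le C(R-\rho)^{-N-1}(I_1+I_2+I_3+I_4),
\]
where, for $s=p$ or $s=2$,
\begin{align*}
I_1&=\|\delta w\|_{2,R}^2,&I_2&=\|\delta S\|_{s',R}\big(\|\delta w\|_{s,R}+\ell\big),\\
I_3&=\ell\,\|[w]_1\|_{L^3_tL^1_x(Q_R)},&I_4&=\e\ell^{-1}\big(\|\delta w\|_{3,R}+\ell\big)^3.
\end{align*}
Here the terms containing $J$, $\Pi_2$ and $F$ are bounded by $C\e(\|\delta w\|_{3,R}+\ell)^2\le CI_4$.

Put $Z=Z_\ell(R)$ and $G(t)=\|w(t)\|_{W^{1,p}(B_{3/2})}$, so that $\|G\|_{L^p}\le C$. Interpolating between $L^{\bar p}$ and its Sobolev exponent, we have
\begin{equation}\label{eq:Sob}
\|[w]_p(t)\|_{L^p(B_1)}\le C\ell G(t),\qquad\|[w]_2(t)\|_{L^2(B_1)}\le C\ell^{\alpha/2}G(t).
\end{equation}
With $s=p$, \eqref{eq:stress} and \eqref{eq:Sob} give
\[
I_1\le CZ^{1-\frac{\bar p}2}\ell^{\frac{\alpha\bar p}2},\qquad I_2\le CZ^{1-\frac1{\bar p}}\ell,\qquad I_3\le CZ^{\frac{3-p}6}\ell^{1+\frac p3}.
\]
By Young's inequality these contribute $\frac12Z$, plus a power of $(R-\rho)^{-1}$ times $C(\ell^\alpha+\ell^{\bar p}+\ell^2)$. Since $I_4\le C\e\ell^{-1}$, the iteration lemma proves \eqref{eq:incr1}. If we keep $I_4$ as it is, the same argument proves \eqref{eq:incr2} for $p\ge2$.

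For $p<2$ take $s=2$. Then
\[
I_1+I_2\le C(\mu)\big(\|\delta w\|_{3,R}+Z^{1/2}\big)\big(\|\delta w\|_{3,R}+\ell\big),
\]
and $\|\delta w\|_{3,R}^2\le\ell^2+\ell^{-1}\|\delta w\|_{3,R}^3$. So \eqref{eq:incr2} follows in the same way.
\end{proof}

\section{Proof of Theorem \ref{thm:strong}}

{\bf Step I. The normalization \eqref{eq:norm} reproduces itself.} We claim that there is $\theta=\theta(p,\nu)$ with the following property. If \eqref{eq:norm} holds and $\e\le\theta^3$, then \eqref{eq:norm} also holds for the rescaled solution \eqref{eq:scaling} with $r=\theta$, after a function of $t$ is subtracted from $\tilde\pi$.

The bound for $\tilde a$ holds because $\kappa>1$. By \eqref{eq:incr1},
\begin{equation}\label{eq:Zl}
Z_\ell(\tfrac34)\le C\ell^\alpha\qquad\text{for }\theta\le\ell\le\tfrac18.
\end{equation}
By \eqref{eq:osc}, the means of $w(t)$ over $B_{\ell/4}$ and $B_{\ell/8}$ differ by at most $C\ell^{(\alpha-3)/2}$. Summing over dyadic $\ell\ge8\theta$, we obtain $\int_{B_{2\theta}}|w(t)|^2\le C\theta^\alpha$ for $|t|<\frac14$. Put $\beta=\alpha+2\kappa-5$, which is positive by \eqref{eq:exponents}. Then \eqref{eq:factors}, \eqref{eq:osc} and \eqref{eq:Zl} give
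\[
\sup_{|t|<4}\int_{B_2}|\tilde w|^2+\int_{Q_2}\Big|\tilde\V-\fint_{B_2}\tilde\V\Big|^2\le C\theta^\beta.
\]
Integration by parts shows that $|\int D\tilde u\,\eta\,dx|\le C$. By \eqref{eq:Jensen} we conclude that $\int_{Q_2}|D\tilde u|^p\le C$. Korn's inequality and \eqref{eq:GN} now give
\[
\|\tilde w\|_{L^3(Q_2)}\le C\theta^{\beta/5}.
\]

For the pressure we use \eqref{eq:osc} and \eqref{eq:split} with $\ell=8\theta$, $\rho=\frac12$ and $R=\frac34$. By \eqref{eq:stress}, \eqref{eq:Pi} and \eqref{eq:Zl}, the integrals of $|\Pi_1|^{p'}$, $|\e\Pi_2|^{3/2}$ and $|\Pi_3|^{3/2}$ over $B_{2\theta}\times(-\frac14,\frac14)$, averaged in $y$, are at most
\[
C\theta^{\alpha\min\{1,p'/2\}},\qquad C\theta^{9/2},\qquad C\theta^{9/2}.
\]
Rescaling multiplies the first by $\theta^{2\kappa-5}$ and the other two by at most $\theta^{-3}$. By \eqref{eq:exponents} and $p'\ge\frac32$, the norm of $\tilde\pi-\fint_{B_2}\tilde\pi$ in $L^{3/2}(Q_2)$ is at most $C$ times a positive power of $\theta$. The claim follows for small $\theta$, and we set $\e_0=\theta^3$.

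{\bf Step II. A bound at all scales.} By \eqref{eq:small}, condition \eqref{eq:norm} holds on $Q_2(z)$ for every $z=(x,t)\in Q_2$. Rescaling decreases both $\e$ and $\mu$, so Step I can be repeated indefinitely. After $k$ repetitions, \eqref{eq:energy} gives
\[
\fint_{B_{\theta^k}(x)}|w(t)|^2\le C\theta^{2k(1-\kappa)}.
\]
Consequently
\begin{equation}\label{eq:Morrey}
|\nabla u_\ell|\le C\ell^{-\kappa}\qquad\text{in }Q_2,\quad0<\ell\le1.
\end{equation}

{\bf Step III. Gain of derivatives.} In this step constants may depend on $\mu$ and $\rho$. Suppose that, for some $b\in[0,2)$,
\begin{equation}\label{eq:ind}
Z_\ell(\rho)\le C\ell^b\qquad\text{for all }\rho<1\text{ and all small }\ell.
\end{equation}
This is true for $b=0$ by \eqref{eq:energy}. Put $b'=2$ if $b+\gamma>2$, and $b'=b+\frac\gamma2$ otherwise. We prove \eqref{eq:ind} for $b'$.

Since $\eta_{\ell/2}\le C\eta_\ell$, \eqref{eq:Jensen} gives $|V(Du_\ell)-V(Du_{\ell/2})|\le C[\V]_2$. By \eqref{eq:mono},
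\[
|A-B|^3\le C(\mu+|A|+|B|)^{3-p}|V(A)-V(B)|^2.
\]
Combining these with \eqref{eq:Morrey} and \eqref{eq:ind}, we get
\[
\|Du_\ell-Du_{\ell/2}\|_{L^3(Q_\rho)}^3\le C\ell^{b-\kappa(3-p)}=C\ell^{b+\gamma-2}.
\]
Summing over the dyadic scales above $\ell$ and using Korn's inequality, we find
\[
\|\nabla u_\ell\|_{L^3(Q_\rho)}\le C\ell^{\sigma-1},\qquad\sigma=\tfrac13(b'+1)\in(0,1].
\]
Comparing both $u_\ell$ and $u_{\ell/2}$ with $(u_\ell)_{\ell/2}$ gives $\|u_\ell-u_{\ell/2}\|_{L^3(Q_\rho)}\le C\ell^\sigma$ for every $\rho<1$. Summing over the scales below $\ell$ gives $\|u-u_\ell\|_{L^3(Q_\rho)}\le C\ell^\sigma$. Hence $\|\delta w\|_{3,\rho}\le C\ell^\sigma$ for every $\rho<1$, and \eqref{eq:incr2} yields \eqref{eq:ind} with exponent $3\sigma-1=b'$.

After finitely many steps we have $Z_\ell(\frac12)\le C\ell^2$. By \eqref{eq:osc}, $\nabla w_\ell$ is bounded in $L^\infty_tL^2_x(Q_{1/2})$ and $\nabla\V_\ell$ is bounded in $L^2(Q_{1/2})$. Letting $\ell\to0$ proves \eqref{eq:strong}. \qed

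\section{Proof of Theorem \ref{thm:grad}}

Here $\e=\mu=1$ and $z_0=0$. We first prove an excess decay by the compactness method, as in \cite{Lin,Se}, and then check its hypotheses.

{\bf Step I. The linear system.} Let $\mathbb A$ be a constant linear map of symmetric matrices with $\mathbb AB:B\ge c|B|^2$ and $|\mathbb A|\le c^{-1}$. Let $(v,q)\in L^3\times L^{3/2}$ solve
\begin{equation}\label{eq:lin}
\partial_tv-\dv(\mathbb ADv)+\nabla q=0,\qquad\dv v=0\qquad\text{in }Q_{3/4}.
\end{equation}
We claim that for every $j$
\begin{equation}\label{eq:linest}
\|\nabla^jv\|_{L^\infty(Q_{2/3})}+\|(\nabla^j\partial_tv,\nabla^jq)\|_{L^{3/2}_tL^\infty_x(Q_{2/3})}\le C(j,c)\big(\|v\|_3+\|q\|_{3/2}\big).
\end{equation}
We may mollify in $x$ and assume $\|v\|_3+\|q\|_{3/2}\le1$. Each estimate below is on a slightly smaller cylinder than the previous one. The energy identity gives
\[
\|v\|_{L^\infty_tL^2_x}^2+\|\nabla v\|_2^2\le C\big(\|v\|_3+\|q\|_{3/2}\big)\|v\|_3.
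\]
By interpolation between $L^2$ and $L^{10/3}$, the difference $v^h=v(\cdot+h)-v$ satisfies $\|v^h\|_3\le C|h|^{1/6}$. The energy estimate for $(v^h,q^h)$ then gives $\|\nabla v^h\|_2\le C|h|^{1/12}$. As in \eqref{eq:Pi}, $\|q^h\|_{3/2}\le C|h|^{1/12}$. Repeating the argument, we see that differences of order $n$ are $O(|h|^{n/12})$ in $L^3\times L^{3/2}$. So all spatial derivatives are bounded in these spaces, and the equation gives \eqref{eq:linest}.

{\bf Step II. Decay of the excess.} For a given splitting define
\[
E(r)=\frac1r\Big(\fint_{Q_r}|w|^3\Big)^{\frac13}+\Big(\fint_{Q_r}|\pi|^{\frac32}\Big)^{\frac23}+r^{\frac18}.
\]

\begin{lemma}\label{lem:decay}
For every $M\ge1$ there are $\theta_1,\e_1\in(0,1)$ and $C_1$ with the following property. Suppose that
\[
r^{3/4}|a|+|\nabla a|+|\nabla^2a|\le M\ \text{ in }Q_r,\qquad\osc_{Q_r}\nabla a+E(r)\le\e_1.
\]
Then there is a change of splitting as in Lemma \ref{lem:gauge}, with $|A|+r^{-1}\sup|c|\le C_1E(r)$, after which the excess on $Q_{\theta_1r}$ is at most $\frac12E(r)$.
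\end{lemma}

\begin{proof}
Constants may depend on $M$. For a number $E\in(0,1]$ define on $Q_1$
\[
v=\frac w{rE},\quad q=\frac\pi E,\quad b=ru,\quad f=\frac rE\big(\dv S(Da)-u\cdot\nabla a\big),
\]
\[
G(B)=E^{-1}\big(S(Da+EB)-S(Da)\big),
\]
where the right-hand sides are evaluated at $(rx,r^2t)$. Then \eqref{eq:w} and \eqref{eq:LEI} become
\begin{gather}
\partial_tv+b\cdot\nabla v-\dv G(Dv)+\nabla q=f,\label{eq:v}\\
\partial_t\frac{|v|^2}2+\dv\Big(b\frac{|v|^2}2+qv-G(Dv)v\Big)+G(Dv):Dv\le f\cdot v.\label{eq:vLEI}
\end{gather}
Put $\Phi(B)=(1+E|B|)^{p-2}|B|^2$. By \eqref{eq:mono} and $p\le3$, whenever $E|B'|\le1$,
\begin{equation}\label{eq:G}
\begin{gathered}
(G(B)-G(B')):(B-B')\ge c\,\Phi(B-B'),\qquad|B|^{\bar p}\le C(1+\Phi(B)),\\
|G(B)-G(B')|^{3/2}\le C\big(\Phi^{3/4}+\Phi\big)(B-B').
\end{gathered}
\end{equation}

The numbers $\theta_1$ and $C_1$ will be fixed below in terms of $M$. If no $\e_1$ works, there is a sequence of counterexamples with $E_k=E(r_k)\to0$ and $\osc\nabla a_k\to0$. Take $E=E_k$ above. Then $\|v_k\|_3+\|q_k\|_{3/2}\le C$ and
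\[
\|b_k\|_3+\|f_k\|_3\le Cr_k^{1/8}\to0.
\]
Testing \eqref{eq:vLEI} with $\zeta^3$ and using \eqref{eq:G}, we see that on $Q_{3/4}$ the sequence $v_k$ is bounded in $L^\infty_tL^2_x\cap L^{\bar p}_tW^{1,\bar p}_x$, and $G_k(Dv_k)$ is bounded in $L^{3/2}$. By \eqref{eq:v}, \eqref{eq:GN} and the Aubin--Lions lemma, a subsequence satisfies $v_k\to v$ in $L^3(Q_{3/4})$ and $q_k\rightharpoonup q$ in $L^{3/2}$.

We may assume that $Da_k$ converges uniformly to a constant matrix $B_0$. Put $\mathbb A=S'(B_0)$. Since $S\in C^1$, $G_k(Dv_k)-\mathbb ADv_k$ tends to zero in measure, and hence weakly in $L^{3/2}$. Therefore $(v,q)$ solves \eqref{eq:lin}, and \eqref{eq:linest} applies.

To control the pressure we need strong convergence of the stresses. Let $0\le\psi\in C_c^\infty(Q_{2/3})$. By \eqref{eq:vLEI} and the energy identity for $v$,
\begin{align*}
\limsup_k\int G_k(Dv_k):Dv_k\,\psi&\le\int\frac{|v|^2}2\partial_t\psi+\big(qv-(\mathbb ADv)v\big)\cdot\nabla\psi\\
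&=\int\mathbb ADv:Dv\,\psi.
\end{align*}
Since $G_k(Dv)\to\mathbb ADv$ uniformly, it follows that
\[
\int\big(G_k(Dv_k)-G_k(Dv)\big):(Dv_k-Dv)\,\psi\to0.
\]
By \eqref{eq:G}, $G_k(Dv_k)\to\mathbb ADv$ in $L^{3/2}(Q_{3/5})$.

Take $\chi\in C_c^\infty(B_{3/5})$ equal to one on $B_{1/2}$. Write $q_k=q_k^1+h_k$, where
\[
q_k^1=\Delta^{-1}\Big(\dv\dv\big(\chi(G_k(Dv_k)-v_k\otimes b_k)\big)+\dv(\chi f_k)\Big).
\]
Then $q_k^1\to q^1$ in $L^{3/2}(Q_{1/2})$, and $|\nabla q^1|\le C$ by \eqref{eq:linest}. The functions $h_k$ are harmonic in $x$ and converge weakly in $L^{3/2}(Q_{1/2})$ to $q-q^1$. Set
\[
A=\nabla v(0,0),\qquad c_k(t)=v(0,0)-\int_0^t\nabla h_k(0,s)\,ds.
\]
Then $|A|+\sup|c_k|\le C_1$, which fixes $C_1$. The $c_k$ converge uniformly to a function $c$, and $|\partial_t(v(0,t)-c(t))|\le C$ by \eqref{eq:lin}. By \eqref{eq:linest}, $\nabla v$ is Lipschitz in $x$ and $\frac13$-H\"older in $t$. So for $\theta\le\frac14$,
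\[
|v-c(t)-Ax|\le C\theta^{5/3}\qquad\text{in }Q_\theta.
\]
Taylor's formula for the harmonic functions $h_k$ gives
\[
\limsup_k\Big(\fint_{Q_\theta}\big|q_k+c_k'\cdot x-h_k(0,t)-q^1(0,t)\big|^{\frac32}\Big)^{\frac23}\le C\theta+C\theta^{2-\frac43}.
\]
Return to the original variables and apply Lemma \ref{lem:gauge}. For large $k$, the new excess on $Q_{\theta r_k}$ is at most $(C\theta^{2/3}+\theta^{1/8})E_k$. Choosing $\theta=\theta_1$ so that the bracket is less than $\frac12$, we reach a contradiction.
\end{proof}

{\bf Step III. The mean gradient stays bounded.} Assume (i) or (ii), so that $X(r)\to0$. From now on $r$ is small, constants may depend on the solution, and $\|\cdot\|_s$ is the averaged $L^s$ norm on $Q_r$. Define
\begin{gather*}
A_r(t)=\nabla w_r(0,t),\qquad m(r)=1+\sup_{|t|<r^2}|A_r(t)|,\qquad\omega(r)=X(r)^{1/3}+r^{1/4},\\
P(r)=\|\pi-\pi_r(0,t)-x\cdot\nabla\pi_r(0,t)\|_{3/2},
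\end{gather*}
and put $\bar u=u_r(0,t)$ and $\xi=Du_r(0,t)$. The quantity $P(r)$ is comparable to the distance of $\pi$ from the functions that are affine in $x$. By \eqref{eq:strong} and Sobolev's inequality,
\begin{equation}\label{eq:crude}
\sup_{|t|<r^2}\fint_{B_r}|u|^2\le Cr^{-1},\qquad m(r)\le Cr^{-3/2}.
\end{equation}

Poincar\'e's inequality and \eqref{eq:Jensen} give $\|\V-V(\xi)\|_2^2\le CX(r)$. By \eqref{eq:mono}, this bounds $\|Du-\xi\|_p$ by $CX^{1/p}$ if $p\ge2$, and by $CX^{1/2}(m+\|Du-\xi\|_p)$ if $p\le2$. With Korn's inequality and \eqref{eq:stress} we obtain
\begin{equation}\label{eq:a}
\|\nabla w-A_r\|_p+\|S(Du)-S(\xi)\|_{3/2}\le Cm\omega.
\end{equation}
In particular $\|\nabla u\|_p\le Cm$. By \eqref{eq:GN} and \eqref{eq:crude},
\begin{equation}\label{eq:b}
\|u-\bar u\|_3^2\le Cr^{-2/5}(rm)^{6/5}\le Cr^{1/2}m\le Cm\omega.
\end{equation}
Put $Y=S(Du)-S(\xi)-(u-\bar u)\otimes(u-\bar u)$. Then $\|Y\|_{3/2}\le Cm\omega$, and
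\begin{equation}\label{eq:Y}
\partial_tw=\dv Y-\bar u\cdot\nabla u-\nabla\pi,\qquad\Delta\pi=\dv\dv Y.
\end{equation}
Split $\pi$ into $\Delta^{-1}\dv\dv(1_{B_r}Y)$ and a harmonic function. Taylor's formula, as in Step II, gives $P(\theta r)\le C\theta^{2/3}P(r)+C(\theta)m\omega$. Fix $\theta$ so that
\begin{equation}\label{eq:c}
P(\theta r)\le\tfrac14P(r)+Cm(r)\omega(r).
\end{equation}
Next test the first equation in \eqref{eq:Y} with $\nabla\eta_r$. Affine pressures drop out, and $r|\bar u|\le Cr^{1/2}$. Hence
\begin{equation}\label{eq:d}
\osc_{|t|<r^2}A_r\le C(P+m\omega).
\end{equation}

Let $r_k=\theta^k$, $P_k=P(r_k)$, $\omega_k=\omega(r_k)$ and $n_k=1+|A_{r_k}(0)|$. For large $k$, \eqref{eq:d} and \eqref{eq:c} give
\begin{equation}\label{eq:rec}
m(r_k)\le2n_k+CP_k,\qquad P_{k+1}\le\tfrac12P_k+Cn_k\omega_k.
\end{equation}
We claim that $n_k$ is bounded. In case (i) this follows directly from the assumption. In case (ii), \eqref{eq:a} bounds the mean of $|A_{r_{k+1}}-A_{r_k}|$ over $|t|<r_{k+1}^2$ by $Cm(r_k)\omega_k$. Using \eqref{eq:d} at both scales, we get
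\[
n_{k+1}\le n_k+C\big(P_k+P_{k+1}+n_k\omega_k+n_{k+1}\omega_{k+1}\big).
\]
Together with \eqref{eq:rec}, this shows that for a large constant $\Lambda$ the numbers $y_k=n_k+\Lambda P_k$ satisfy
\[
(1-C\omega_{k+1})\,y_{k+1}\le(1+C\Lambda\omega_k)\,y_k.
\]
Since $\sum\omega_k<\infty$ in case (ii), the claim follows. In both cases, \eqref{eq:rec} now shows that $m(r_k)$ is bounded and $P_k\to0$.

{\bf Step IV. The excess becomes small.} For $r=r_k$ apply Lemma \ref{lem:gauge} with $g=w_r(0,t)+A_r(0)x$ and $c_0=-\pi_r(0,t)$. By \eqref{eq:crude} and Step III, the new $a$ satisfies
\[
r^{3/4}|a|+|\nabla a|+|\nabla^2a|\le\tfrac12M\quad\text{in }Q_r,
\]
with $M$ independent of $k$. Its gradient has changed only by a constant, so $\osc_{Q_r}\nabla a\to0$.

Form $v,q,b,f,G$ from the new splitting as in Step II, with $E=1$. By \eqref{eq:a}, \eqref{eq:d} and $\int v\eta\,dx=0$,
\[
\|v\|_{L^p_tW^{1,p}_x(Q_1)}\to0\qquad(k\to\infty).
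\]
Computing $\partial_tw_r(0,t)$ from \eqref{eq:Y}, we find $\|q\|_{L^{3/2}(Q_1)}\le C(P+m\omega)\to0$. Moreover $b$ and $f$ are bounded in $L^3(Q_1)$, $G(Dv)$ is bounded in $L^{3/2}(Q_1)$, and $G(Dv):Dv\ge0$. Put $e(\rho)=\|v\|^2_{L^\infty_tL^2_x(Q_\rho)}$. For $\frac12\le\rho<R\le1$, \eqref{eq:vLEI} and \eqref{eq:GN} give
\[
e(\rho)\le\frac C{R-\rho}\big(1+\|v\|_{L^3(Q_R)}^2\big)\le\frac C{R-\rho}\big(1+e(R)^{2/5}\big).
\]
By Young's inequality and the iteration lemma, $e(\frac12)\le C$. Then \eqref{eq:GN} gives $\|v\|_{L^3(Q_{1/2})}\to0$. Thus $E(r_k/2)\to0$ for the new splittings.

{\bf Step V. Continuity of the gradient.} Fix $k$ large, and let $w$ refer to the splitting of Step IV. For every $z\in Q_{r_k/4}$, the excess on $Q_{r_k/4}(z)$ is at most $CE(r_k/2)$, so Lemma \ref{lem:decay} applies there. It can be iterated: the excess is halved at each step, so the total change of $a$ is small and the bound $M$ persists.

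With $\rho_j=\theta_1^jr_k/4$, we obtain functions $c_{j,z}(t)$ and matrices $A_j(z)$ such that
\[
|A_{j+1}(z)-A_j(z)|+\frac1{\rho_j}\fint_{Q_{\rho_j}(z)}|w-c_{j,z}(t)-A_j(z)x|\le C2^{-j}.
\]
Let $W_j$ be a parabolic space-time mollification of $\nabla w$ at scale $\rho_j$. Integration by parts in $x$ gives $|W_j(z)-A_j(z)|\le C2^{-j}$. The continuous functions $W_j$ therefore converge uniformly on $Q_{r_k/4}$, and their limit is $\nabla w$. Hence $\nabla u=\nabla w+\nabla a$ is continuous near the origin. \qed

\section{The size of the singular set}

{\bf Proof of Corollary \ref{cor}.} Let $\Sigma_1$ be the relatively closed set of points having no neighbourhood in which \eqref{eq:strong} holds. We first show that $\mathcal P^3(\Sigma_1)=0$.

Fix a compact set $K\subset\Sigma_1$. Put $g=|w|^3+|\pi|^{3/2}$ and, with $\tau$ as in \eqref{eq:scaling},
\[
\mathcal C_r(z)=B_{4r}(x)\times(t-16\tau,t+16\tau).
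\]
For small $r$, the solution rescaled around any $z\in K$ has Reynolds number $r^\gamma\le\e_0$, and $\tilde a$ satisfies the bound in \eqref{eq:small}. By Theorem \ref{thm:strong} and \eqref{eq:factors},
\[
\int_{\mathcal C_r(z)}g>r^d\qquad\text{for all }z\in K.
\]
Choose a maximal disjoint family of these cylinders. Let $N_r$ be their number and $U_r$ their union. Then
\[
N_r\le r^{-d}\int_{U_r}g,\qquad|U_r|\le Cr^{3-d}\tau\le Cr^2.
\]
The cylinders with doubled radius and length cover $K$. Each of them is covered by $C\max\{1,\tau r^{-2}\}=Cr^{d-3}$ parabolic cylinders of radius $r$. Hence
\[
\mathcal P^3(K)\le C\liminf_{r\to0}\int_{U_r}g=0.
\]

Outside $\Sigma_1$ the function $|\nabla\V|^2$ is locally integrable. By the Vitali covering argument of \cite[Section 6]{CKN}, for $0<s<5$ we have
\[
\lim_{r\to0}r^{-s}\int_{Q_r(z)}|\nabla\V|^2=0\qquad\text{for }\mathcal P^s\text{-almost every }z\notin\Sigma_1.
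\]
For $3<s<5$, Theorem \ref{thm:grad}(ii) shows that these points are regular. Thus $\mathcal P^s(\Sigma)=0$ for all $s>3$.

Finally fix a time $t_0$. Every time slice of a $\mathcal P^3$-null set is Lebesgue null. So for almost every $x_0$ we have $(x_0,t_0)\notin\Sigma_1$ and $X(r)\to0$. By \eqref{eq:strong} and weak continuity in time, $\nabla u(\cdot,t_0)$ is locally square integrable outside the slice of $\Sigma_1$. Hence almost every $x_0$ is also a Lebesgue point of $|\nabla u(\cdot,t_0)|$. At such points Theorem \ref{thm:grad}(i) applies. \qed

\section{Proof of Theorem \ref{thm:exist}}

{\bf Step I. Approximation.} By a diagonal argument it suffices to work on a finite interval $(0,t_1)$. Constants may depend on the data, on $t_1$ and on compact subsets of $\Omega$.

Put $S^j(A)=S(A)+j^{-1}|A|A$. This stress is monotone and has the growth and coercivity of the case $p=3$. By the classical theory \cite{La}, \cite[Chapter 2, Section 5]{Lions}, the corresponding system has a weak solution $u^j\in C([0,t_1];H)\cap L^3(0,t_1;W_3)$ with $u^j(0)=u_0$, and $u^j$ satisfies the energy identity. Therefore $u^j$ is bounded in $L^\infty_tH\cap L^p_tW_p$, $S(Du^j)$ is bounded in $L^{3/2}$, and $j^{-1}|Du^j|^2\to0$ in $L^{3/2}$. By the Aubin--Lions lemma and the bound in $L^{5p/3}$, a subsequence converges in $L^3$ to a field $u$. This field is weakly continuous in $H$, and $u(0)=u_0$.

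Extend $S^j=S^j(Du^j)$ and $u^j$ by zero, and define
\begin{equation}\label{eq:constr}
\begin{gathered}
\pi^j=\Delta^{-1}\dv\dv(S^j-u^j\otimes u^j),\\
w^j(t)=u_0+\int_0^t\dv(S^j-u^j\otimes u^j-\pi^jI)\,ds,\qquad a^j=u^j-w^j.
\end{gathered}
\end{equation}
Then $\pi^j$ is bounded in $L^{3/2}$, and $\dv a^j=0$ in $\Omega$. By the weak formulation, $a^j(t)$ annihilates all divergence free test fields in $\Omega$. It is therefore curl free and harmonic. Being bounded in $L^\infty_tW^{-1,3/2}$, the sequence $a^j$ is bounded in $L^\infty_tC^n_{loc}(\Omega)$ for every $n$.

Pass to weak limits of $S^j$ and $\pi^j$, and define $w$ and $a$ by \eqref{eq:constr}. Then $a^j(t)\to a(t)$ in $C^n_{loc}$ for almost every $t$, and so $w^j\to w$ in $L^3_{loc}$. The field $a$ is harmonic in $x$ and weakly continuous in $t$. Hence it satisfies Definition \ref{def}(i).

Locally, $w^j\in L^3_tW^{1,3}_x$ and $\partial_tw^j\in L^{3/2}_tW^{-1,3/2}_x$. We may therefore test the equation for $w^j$ with $\psi w^j$. This gives \eqref{eq:LEI}, with equality and with the stress $S^j$.

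{\bf Step II. Convergence of the gradients.} We use Lemma \ref{lem:subgrid} and a truncation in time, in the spirit of the weighted estimates of \cite{MNRR}. Since $S^j-S$ is monotone, \eqref{eq:subgrid} holds for $u^j$ with a constant $c$ independent of $j$. For $0\le\zeta\in C_c^\infty(\Omega)$ put
\[
y(t)=\int[w^j]_2^2\,\zeta,\qquad\mathcal D(t)=\int[V(Du^j)]_2^2\,\zeta,\qquad G(t)=1+\|u^j(t)\|_{W^{1,p}}.
\]
The function $y$ is absolutely continuous. On the support of $\zeta$ we have
\[
|\langle w^j,u^j\rangle|\le C\big([w^j]_2^2+\ell^2\big),\qquad|\nabla w^j_\ell|\le C\ell^{-3/\bar p}G.
\]
Hence
\[
y'+c\mathcal D\le C\ell^{-3/\bar p}G\,(y+\ell^2)+e(t),
\]
where $e$ collects the remaining terms of \eqref{eq:subgrid}. By H\"older's inequality, $\|e\|_{L^1}\le C(\|[w^j]_3\|_{L^3}+\ell)$, the last norm being taken over $\operatorname{supp}\zeta\times(0,t_1)$. Interpolation between $L^p$ and $L^{5p/3}$ shows that this tends to zero with $\ell$, uniformly in $j$.

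Since $p>\frac95$, we can choose $\sigma$ with $3/\bar p<\sigma<\alpha$. Multiply the differential inequality by the indicator function of $\{y<\ell^\sigma\}$ and integrate. This gives
\[
c\int_{\{y<\ell^\sigma\}}\mathcal D\,dt\le\ell^\sigma+C\ell^{\sigma-3/\bar p}+\|e\|_{L^1}\to0.
\]
As in \eqref{eq:Sob}, $y\le C\ell^\alpha G^2$, so also $|\{y\ge\ell^\sigma\}|\to0$. Both limits, as $\ell\to0$, are uniform in $j$.

By \eqref{eq:Jensen} and $\eta\le C\,\eta*\eta$, on a compact subset $K$ of the interior of $\{\zeta=1\}$ we have, for small $\ell$,
\[
\int_K|V(Du^j)-V(Du^j_\ell)|^2\,dx\le C\mathcal D(t).
\]
So $V(Du^j)-V(Du^j_\ell)\to0$ locally in measure as $\ell\to0$, uniformly in $j$. For fixed $\ell$, $Du^j_\ell\to Du_\ell$ in $L^3_{loc}$. It follows that $Du^j\to Du$ locally in measure.

{\bf Step III. The limit.} We now have $S^j\rightharpoonup S(Du)$ in $L^{3/2}$. Thus $u$ is a weak solution and \eqref{eq:w} holds. In \eqref{eq:LEI} write
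\[
S^j:Dw^j\ge S(Du^j):Du^j-S^j:Da^j,
\]
and apply Fatou's lemma to the first term on the right. All other terms converge, because $u^j$, $w^j$ and $\nabla a^j$ converge strongly in $L^3_{loc}$, while $S^j$ and $\pi^j$ converge weakly in $L^{3/2}$. So $u$ is suitable.

Finally let $p\ge\frac{11}5$, and let $u$ be any weak solution in the stated class. Define $\pi$, $w$ and $a$ by \eqref{eq:constr}, with $S$ in place of $S^j$. Since $\frac{5p}6\ge p'$, we have $u\otimes u\in L^{p'}$, and hence $\partial_tw\in L^{p'}_tW^{-1,p'}_x$. Testing with $\psi w$ gives \eqref{eq:LEI} with equality. \qed

\end{document}
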